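# On the Complexity of Exotic $\mathbb R^4$'s

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that smooth embeddability of exotic $\mathbb R^4$'s is a complete analytic quasi-order: every analytic quasi-order is realized, in a Borel way, by a family of exotic $\mathbb R^4$'s. We also show that diffeomorphism of exotic $\mathbb R^4$'s is a complete analytic set, and so is not Borel. The examples are assembled along trees from copies of a single ribbon $\mathbb R^4$. They are distinguished by Seiberg–Witten invariants reduced modulo infinitely many primes.

---

There are uncountably many smooth manifolds homeomorphic to $\mathbb R^4$ [T1], even among the open subsets of the standard one [DF]. The simplest are the ribbon $\mathbb R^4$'s, made from a ribbon disc complement by attaching Casson handles [BG]. Bižaca [B] asked which choices of these ingredients give exotic manifolds, and tested them by placing their compact pieces in a sequence of closed 4-manifolds. Eli, Hom and Lidman [EHL] have recently distinguished infinitely many explicit examples. Behind this work lie two general problems: to classify the exotic $\mathbb R^4$'s, and to describe which of them embed in which.

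Little has been known about either. The embedding order contains a two-parameter family [G1] and has a largest element [FT]. Bergfalk and Smythe [BS, Question 6] ask for the Borel complexity of the classification. They report a lower bound due to Gompf and Panagiotopoulos, namely eventual equality of binary sequences, which is a Borel relation with countable classes. This paper determines the complexity of the embedding order and shows that the classification is not Borel.

A subset of a Polish space is *analytic* if it is the projection of a Borel set. It is *complete analytic* if every analytic set is a Borel preimage of it, in which case it is not Borel [K]. Embeddability and diffeomorphism are both analytic, since each asserts the existence of a map. Our examples are open subsets of one manifold $R_{\max}$ homeomorphic to $\mathbb R^4$. Each is the union of some members of a fixed countable family of open sets, and a family of examples is called *Borel* if the choice of members is Borel in the parameter. Such a family is also Borel when manifolds are coded by atlases or triangulations.

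**Theorem 1.** *For every analytic quasi-order $\preceq$ on a Polish space $Z$ there is a Borel family $\{R_z\}_{z\in Z}$ of exotic $\mathbb R^4$'s such that $z\preceq z'$ if and only if $R_z$ embeds smoothly in $R_{z'}$.*

**Theorem 2.** *Diffeomorphism of exotic $\mathbb R^4$'s is complete analytic as a set of pairs. More precisely, there are Borel families $R_L$ and $R'_L$, indexed by the linear orders $L$ on $\mathbb N$, such that $R_L$ is diffeomorphic to $R'_L$ if and only if $L$ is not a well-order. Moreover, equality of countable sets of reals is Borel reducible to diffeomorphism of exotic $\mathbb R^4$'s.*

Theorem 1 is best possible. It shows that every analytic equivalence relation, for instance isomorphism of countable groups or of separable Banach spaces, is an instance of mutual embeddability of exotic $\mathbb R^4$'s. In both theorems the maps are not required to preserve orientation.

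We will associate an exotic $\mathbb R^4$ to every labelled tree. Each node contributes a torus. We arrange that certain surgeries on these tori force the Seiberg–Witten invariant of a surrounding closed manifold to be divisible by prescribed primes. An integer divisible by infinitely many primes is zero, and this lets us follow the branches of one tree inside another. The use of divisibility to record a tree comes from the theory of torsion-free abelian groups [H], [DM]. Testing an open manifold in a sequence of closed ones, with blow-ups to remove clasps, follows [B] and [BG].

From now on manifolds are smooth and oriented, and embeddings of 4-manifolds preserve orientation unless we say otherwise. An *essential torus* is an embedded torus with trivial normal bundle and nonzero rational homology class. A *closed manifold* is a closed connected 4-manifold $X$ with $b^+>1$. We write
$$sw(X)\in\mathbb Z[H_2(X)/\text{torsion}]$$
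for the sum of the duals of the classes $c_1(\mathfrak s)$, weighted by the Seiberg–Witten invariants of the spin$^c$ structures $\mathfrak s$. It is defined up to sign. For a prime $p$, we say that $X$ is *$p$-good* if $sw(X)\not\equiv0 \pmod p$. We need the following facts.

**(A)** A closed symplectic manifold is $p$-good for every $p$. Indeed, the canonical spin$^c$ structure has invariant $\pm1$, and no other one with nonzero invariant has the same pairing with the symplectic class [T2]. Blowing up preserves $p$-goodness. If $X$ contains a sphere of square zero with nonzero rational class, then $sw(X)=0$ [FS1].

**(B)** A fiber sum $X$ of $p$-good manifolds $X_1,X_2$ along essential tori $F_1,F_2$ is $p$-good, and essential tori in $X_i-F_i$ remain essential. To see this, divide rational homology by the rim tori. By the Mayer–Vietoris sequence, the resulting quotient of $H_2(X_i-\nu F_i)$ injects both into $H_2(X_i)$ and into the quotient of $H_2(X)$. In the latter, Taubes' gluing theorem [T3] reads
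$$sw(X)=\pm\, sw(X_1)\,sw(X_2)\,(t^{-1}-t)^2,$$
where $t\neq1$ is the class of the torus. The group ring of a torsion-free abelian group over $\mathbb F_p$ has no zero divisors.

**(C)** A compact Stein surface embeds in a closed symplectic manifold with $b^+>1$ [LM]. Attaching a 2-handle along a Legendrian knot with framing $tb-1$ preserves the Stein property [GS, Chapter 11].

Let $\operatorname{Tr}(J)$ denote the 4-ball with a 0-framed 2-handle attached along a knot $J$. Let $J_0$ be the left-handed trefoil. From now on $J$ is the fourth iterated untwisted negative Whitehead double of $J_0$, and $J^*$ is its mirror image. The positive double of a Legendrian knot, taken along the contact framing, has $tb=1$ [AM]. Since the right-handed trefoil has $tb=1$, stabilizing before each doubling shows that $\operatorname{Tr}(J^*)$ is Stein. In particular $J^*$ is not slice.

We also fix a null-homologous knot $P$ in $S^1\times D^2$. Take four parallel copies of the core, replace each by its untwisted positive Whitehead double, and form the connected sum along three short bands. It has three properties.

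- **(P1)** If the solid torus is placed in $S^3$ unknotted and untwisted, then $P$ is an unknot.
- **(P2)** Changing four positive crossings makes $P$ bound a disc in the solid torus.
- **(P3)** In a neighborhood of a Legendrian curve, with the contact framing, $P$ has a representative with $tb=4+3=7$. Since $J_0$ has one with $tb=-6$, the knot $J_0\#P$ has one with $tb=2$, and hence one with $tb=1$.

Regard $T^2\times D^2$ as the cotangent disc bundle of the torus. Its boundary contains a Legendrian curve $\{pt\}\times S^1\times\{pt\}$ whose contact framing is the product framing. Attach a 0-framed 2-handle $h_\Pi$ along $J_0\#P$ in a neighborhood of this curve, and a Stein handle along a disjoint circle $\{pt\}\times\partial D^2$. Take the boundary sum with $\operatorname{Tr}(J^*)$, and attach a $(-2)$-framed handle along a meridian of $J^*$. The result is Stein. By (C) it lies in a closed symplectic manifold, which we call $\Pi$. The torus $F_\Pi=T^2\times\{0\}$ is essential in $\Pi$, because it meets a sphere once.

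**Lemma 3.** *If a closed manifold $X$ contains $\operatorname{Tr}(J)$ and an essential torus disjoint from it, then $sw(X)=0$.*

*Proof.* Form the fiber sum of $X$ and $\Pi$ along the given torus and $F_\Pi$. It contains $\operatorname{Tr}(J)\,\natural\operatorname{Tr}(J^*)$. With suitable string orientations $J\#J^*$ is slice, so this boundary sum contains a sphere of square zero representing the sum or difference of the two generators. The sphere has intersection number $\pm1$ with the sphere formed by the $(-2)$-framed handle. By (A) the fiber sum has $sw=0$. By (B), $X$ is not $p$-good for any $p$. ∎

A similar argument with connected sums appears in [MMP]. The next lemma allows us to create copies of $\operatorname{Tr}(J)$ without changing the underlying topology. Let $h=D^2\times D^2$ be a 2-handle, attached along $\partial D^2\times D^2$.

**Lemma 4.** *There is an open subset $W$ of $D^2\times\operatorname{int}D^2$, containing $\partial D^2\times\operatorname{int}D^2$, with the following properties.*

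1. *$W$ is homeomorphic to $(\partial D^2\times\operatorname{int}D^2)\times[0,1)$, relative to the attaching region.*
2. *If $W$ is attached to $B^4$ along $J_0$ with framing $0$, the union contains $\operatorname{Tr}(J)$.*

*Proof.* Let $c$ and $m$ be the attaching circle and the belt circle of $h$, and let $\mathrm{Wh}$ denote untwisted negative doubling. Since the Whitehead link is symmetric, the link $(\mathrm{Wh}^4c,\,m)$ is isotopic in $\partial h$ to $(\mathrm{Wh}^2c,\,\mathrm{Wh}^2m)$. This is the Whitehead double of the boundary link $(\mathrm{Wh}\,c,\mathrm{Wh}\,m)$. It therefore bounds disjoint locally flat discs in $h$ whose complement has fundamental group freely generated by meridians [F2], [CKP].

Each disc by itself has complement with group $\mathbb Z$ and is bounded by an unknot. By [CP, Theorem 1.2], each is topologically ambient isotopic, relative to $\partial h$, to a standard disc. We may thus assume that $\mathrm{Wh}^4c$ bounds a smooth disc $\Delta$, and that $m$ bounds a disjoint disc $D$ which is the image of the cocore under a homeomorphism fixing $\partial h$. Put $W=(D^2\times\operatorname{int}D^2)-D$. The homeomorphism gives (1), and the union of $B^4$ with a neighborhood of $\Delta$ gives (2). ∎

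We now describe the building block, which is taken from Gompf's infinite order cork [G2]. Let $\Sigma$ be a punctured torus, drawn as a disc with two bands whose cores are $a$ and $b$, and let $H=[-1,1]\times\Sigma$. Choose distinct points $\theta_a,\theta_b\in S^1$. Attach $(-1)$-framed 2-handles to $H\times S^1$ along $\{1\}\times a\times\{\theta_a\}$ and $\{-1\}\times b\times\{\theta_b\}$. Extend their cores across $H\times S^1$ by the annuli $[-1,1]\times a\times\{\theta_a\}$ and $[-1,1]\times b\times\{\theta_b\}$, and delete thin neighborhoods of the resulting two discs. Call the result $Y$.

By [G2, proof of Theorem 1.3], $Y$ is the product of an interval with the figure-eight knot exterior. So $Y$ is a ribbon disc complement, with meridian $\mu=\{1\}\times\{pt\}\times S^1$, and a 0-framed 2-handle along $\mu$ turns it into $B^4$. If $\Theta\subset S^1$ is an arc avoiding $\theta_a$ and $\theta_b$, then $Y$ contains $H\times\Theta$, and $\partial Y$ contains $\partial H\times\Theta$.

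Let $c\subset\{0\}\times\Sigma$ be a curve parallel to the boundary, and let $T=c\times S^1$. To *twist by $n$* is to perform $(-1/n)$-surgery on $c$ in each copy of $H$. This is a surgery on the torus $T$. It gives a manifold $Y_n$ with the same boundary as $Y=Y_0$. Since $c$ is boundary parallel, there is a Dehn twist $\delta$ of the annulus $[-1,1]\times\partial\Sigma$ such that $\delta^n\times\mathrm{id}_{S^1}$ extends to a diffeomorphism $Y_k\to Y_{k+n}$ for all $k$ and $n$.

The torus $T$ is null-homologous in $Y$, and the surgery curve $c$ is null-homologous in $Y-\nu T$. The formula of Morgan, Mrowka and Szabó [MMS] therefore takes the following form.

**(D)** Suppose that a closed manifold $X$ contains $Y$, and let $X_n$ be the result of twisting by $n$. All the groups $H_2(X_n)$ are identified with $H_2(X-\nu T)/H_2(\partial\nu T)$, and essential tori disjoint from $Y$ remain essential. With suitable signs,
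$$sw(X_n)=sw(X)+n\,d,$$
where $d$ does not depend on $n$. In particular, $X$ is $p$-good if and only if $X_p$ is. Also, if $sw(X_{-1})=0$ then $sw(X_1)=2\,sw(X)$.

When we apply (D) in an open manifold, $Y$ will mean a copy of $Y$ pushed slightly into its own interior.

Let $\alpha\subset\Sigma$ be the cocore of the band containing $a$. Put $\gamma_0=\partial([-1,1]\times\alpha)\subset\partial H$ and $\gamma_k=\delta^k(\gamma_0)$. Choose disjoint open intervals $\Theta_k\subset\Theta$ for $k\in\mathbb Z$. Let $\tau_k\subset\partial Y$ be the product of an open annular neighborhood of $\gamma_k$ with $\Theta_k$. These solid tori are disjoint from one another, and we may take them disjoint from $\mu$. We give them the product framing. The curve $\gamma_0$ bounds the disc $[-1,1]\times\alpha$ in $H$, so the diffeomorphism $Y_0\to Y_k$ shows:

**(E)** The framed solid torus $\tau_k$ is the attaching region of a 2-handle embedded inside $Y_k$.

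**Definition 5.** Let $Y$ lie in a closed manifold. We say that $\tau_k$ is *tied* if there are an essential torus $F$ with neighborhood $F\times[0,1]\times\overline\Theta_k$, disjoint from $Y$, and an embedded product $\tau_k\times[0,4]$ which joins $\tau_k$ to
$$(\text{an essential annulus in }F)\times\{0\}\times\Theta_k .$$
The product must preserve the coordinate in $\Theta_k$, and must meet $Y$ and the neighborhood of $F$ only at its ends. The product together with this neighborhood is the *tie*.

**Lemma 6.** *There is a Casson handle $CH$, attached to $Y$ along $\mu$ with framing $0$, with the following property. For each $k\ne0$ there is a closed manifold $V^k\supset Y\cup CH$ which is $p$-good for all $p\nmid k$, and in which $\tau_k$ is tied by a tie disjoint from $CH$. It contains a further essential torus, disjoint from $Y\cup CH$ and from the tie.*

We call this last torus the *spare torus*.

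*Proof.* Embed $\Sigma$ in $S^3$ as a Heegaard torus minus a disc, with neighborhood $H$. Let $L_1$ and $L_2$ be small circles outside $H$ linking the bands that contain $a$ and $b$. Then $c\cup L_1\cup L_2$ is the Borromean rings. Form the link surgery manifold of Fintushel and Stern,
$$U=(K3-\nu(\text{fiber}))\ \cup\ \big((S^3-\nu L_1-\nu L_2)\times S^1\big)\ \cup\ (K3-\nu(\text{fiber})).$$
Here the longitude of each $L_i$ is glued to the meridian of a fiber, and we arrange that its meridian $m_i$ is glued to a vanishing cycle.

The curves $\{1\}\times a$ and $\{-1\}\times b$ bound meridian discs of the two Heegaard solid tori. These discs meet the link once, in $L_1$ and in $L_2$ respectively. So the two curves are joined to $m_1$ and $m_2$ by disjoint annuli. Adding vanishing discs at the levels $\theta_a$ and $\theta_b$ gives the two $(-1)$-framed handles in the definition of $Y$. Thus $Y\subset U$.

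Twisting by $n$ gives the link surgery manifold $U_n$ of the $n$-twisted Whitehead link, whose Alexander polynomial is $\pm n(t_1-1)(t_2-1)$. By the link surgery formula [FS2],
$$sw(U_n)=\pm\, n\,(t_1-2+t_1^{-1})(t_2-2+t_2^{-1}),$$
where $t_i$ is twice the class of the essential torus $m_i\times S^1$. Hence $U_n$ is $p$-good when $p\nmid n$.

Let $F$ be the boundary of a tube around $L_1$, at a level in $\Theta$. Take an arc from $\partial\nu L_1$ to $\partial\nu L_2$ which avoids $H$, multiply it by $S^1$, and cap off both ends in the simply connected $K3$ pieces. This gives a cycle meeting $F$ once, so $F$ is essential in $U_n$. A small annulus joins $\gamma_0$ to a longitude of $L_1$. Thickening it and multiplying by $\Theta_k$ gives a tie for the solid torus around $\gamma_0$ at the levels $\Theta_k$.

Next take a meridian $m$ of $L_2$ away from all this, and fiber sum along $m\times S^1$ with $K3\#\overline{\mathbb{CP}}{}^2$. An annulus $(\text{arc})\times S^1$, missing the tie, joins $\mu$ to a curve on the boundary of the simply connected manifold $(K3\#\overline{\mathbb{CP}}{}^2)-\nu(\text{fiber})$. That curve bounds a singular disc there. A rim torus is an algebraic dual of square zero. By adding the classes of the rim torus and of the exceptional sphere, we can give the disc any framing. Casson's embedding theorem [C] then provides a Casson handle $CH$ attached to $\mu$ with framing $0$. It does not depend on $n$.

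Let $V^k$ be the resulting manifold for $n=-k$. It is $p$-good for $p\nmid k$ by (A) and (B). The diffeomorphism $Y_0\to Y_{-k}$ is the identity near $\mu$, and it carries $\tau_k$ to the solid torus that we have just tied. Another fiber in one of the $K3$ pieces serves as the spare torus. ∎

A *block* is a copy of $Y\cup CH$. Its interior is a ribbon $\mathbb R^4$, in the generalized sense of [B]. We will glue blocks to other pieces along open subsets of their boundaries, and then discard all boundary points that have not been used. Solid tori of the form annulus $\times$ interval are always identified by product maps, chosen so that the union is oriented.

Let $A_r$ be an open planar surface made of $r$ open annuli joined in a row by bands, with $A_r\subset A_{r+1}$. In the handlebody $A_{r+1}\times(\text{interval})$ we define a knot $\kappa$. Put a copy of $P$ in each of the $r+1$ solid tori, join these copies along the bands, and tie in a local copy of $J_0$. This knot is null-homologous, and we give it the corresponding framing.

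Let $r$ be $1$ or $2$, and let $\mathcal P$ be an infinite set of primes. A *distributor* for $\mathcal P$ is a copy of $A_r\times\mathbb R\times[0,1]$. Its *inputs* are the $r$ solid tori $(\text{annulus})\times\mathbb R\times\{0\}$. Choose a locally finite family of open intervals $I_p\subset\mathbb R$, for $p\in\mathcal P$, with disjoint closures. The distributor carries one *gate* for each $p\in\mathcal P$, constructed as follows.

1. Glue on $A_{r+1}\times I_p\times[1,2]$ along $A_r\times I_p\times\{1\}$.
2. Glue the remaining solid torus, $(\text{last annulus})\times I_p\times\{1\}$, to $\tau_p$ in a new block. This is the *control block* of the gate.
3. Attach a copy of $W$ along $\kappa\subset A_{r+1}\times I_p\times\{2\}$.

Write $\tau_1=S^1\times\mathbb R^2$, where one coordinate of $\mathbb R^2$ parametrizes $\Theta_1$. Choose an infinite, locally finite family of closed rectangles in $\mathbb R^2$ lying over disjoint subintervals of $\Theta_1$. The corresponding open solid tori are the *slots* of the block. Finally, fix pairwise disjoint infinite sets of primes $\mathcal Q_n$ and $\mathcal P_{n,u}$, for $n,u\in\mathbb N$.

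**Definition 7.** A *labelled tree* $\mathcal T$ is a nonempty set of finite sequences of natural numbers, closed under initial segments, together with a set $\mathcal T(x)\subset\mathbb N$ of *labels* for each node $x$. The manifold $R_{\mathcal T}$ has one block for each node. For a node $x$ of length $n$ we add the following, with all their gates.

- An *edge distributor* for $\mathcal Q_n$. One input is glued to $\tau_{-1}$ in the block of $x$. If $x$ is not the root, there is a second input, glued to a slot in the block of the parent of $x$.
- For each $u\in\mathcal T(x)$, a *label distributor* for $\mathcal P_{n,u}$. Its single input is glued to a slot in the block of $x$.

The slots are assigned once and for all, one to each possible child and one to each possible label. We also attach the mirror image $\overline W$ of $W$ to the root block, along a small 0-framed right-handed trefoil.

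Let $R_{\max}$ be the manifold of the full tree with all labels. Every $R_{\mathcal T}$ is an open subset of $R_{\max}$, and $\mathcal T\mapsto R_{\mathcal T}$ is a Borel family.

We can build $R_{\mathcal T}$ from the root block and $\overline W$ in *steps*. A step adds a node block together with the distributor joining it to its parent, or a distributor with one input, or a gate together with its control block and its copy of $W$. A *stage* is the open subset of $R_{\mathcal T}$ obtained after finitely many steps. Every compact subset lies in a stage.

**Lemma 8.** *Each $R_{\mathcal T}$ is an exotic $\mathbb R^4$ containing $\operatorname{Tr}(J^*)$. Isomorphic labelled trees give diffeomorphic manifolds. If there is an injection $g:\mathcal S\to\mathcal T$ preserving length and extension, with $\mathcal S(x)\subset\mathcal T(g(x))$ for all $x$, then $R_{\mathcal S}$ embeds in $R_{\mathcal T}$.*

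*Proof.* Up to homeomorphism we may replace each $CH$ by a standard open 2-handle [F1], and each $W$ and $\overline W$ by a collar. Every block then becomes a ball. Each step adds collars, and possibly takes a boundary sum with one more ball. So every stage is homeomorphic to $\mathbb R^4$, and hence so is $R_{\mathcal T}$ [Br]. The copy of $\overline W$ provides $\operatorname{Tr}(J^*)$. Since $J^*$ is not slice, $R_{\mathcal T}$ is exotic.

Any bijection between two subfamilies of our rectangles is induced by an orientation-preserving diffeomorphism of $\mathbb R^2$ that is affine on those rectangles. Such a diffeomorphism is isotopic to the identity. Its product with $\mathrm{id}_{S^1}$ therefore extends over a closed collar of $\tau_1$ in the manifold $\operatorname{int}(Y\cup CH)\cup\tau_1$, and by the identity elsewhere. Thus the diffeomorphism type of $R_{\mathcal T}$ does not depend on how the slots are assigned. This proves the second assertion. The third follows, because $\mathcal S$ is isomorphic to a subtree of $\mathcal T$ with some labels omitted. ∎

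The purpose of a gate is the following.

**Lemma 9.** *Consider the gate for a prime $p$ on some distributor. Twist its control block by $p$. For each input of the distributor that is glued into $\tau_k$ of a node block, where $k=\pm1$, twist that block by $k$. The resulting manifold contains $\operatorname{Tr}(J)$.*

*Proof.* By (E), each of the $r+1$ solid tori at the bottom of $A_{r+1}\times I_p\times[1,2]$ is now the attaching region of a 2-handle lying below it, with the product framing. For the inputs, this handle includes a product piece in the distributor. Shrink everything slightly to make it compact. The handles cancel the 1-handles of $A_{r+1}\times I_p\times[1,2]$, so the union is a 4-ball. The top face lies in its boundary as a standard untwisted handlebody. By (P1), $\kappa$ becomes $J_0$, with framing $0$. Now apply Lemma 4. ∎

In the opposite direction, we need closed manifolds that contain the stages of $R_{\mathcal T}$ and whose invariants are not divisible by most primes.

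**Definition 10.** A *colouring* of $\mathcal T$ declares each node *free* or *blocked*, so that the root is free and the children of a blocked node are blocked. A distributor is *satisfied* if one of its inputs is glued to $\tau_{-1}$ of a free node, or into $\tau_1$ of a blocked node. A prime is *bad* if it belongs to the set of primes of an unsatisfied distributor.

Thus an edge distributor is unsatisfied exactly when it joins a free parent to a blocked child. A label distributor is unsatisfied exactly when its node is free.

**Lemma 11.** *For each stage $\sigma$ of $R_{\mathcal T}$ and each colouring there is a nonempty class of closed manifolds $X\supset\sigma$, called* tests, *with the following properties.*

1. *Each test has $sw(X)\neq0$ and contains an essential torus disjoint from $\sigma$.*
2. *The class depends only on the colours of the nodes in $\sigma$.*
3. *If $\sigma\subset\sigma'$, then each test $X$ for $\sigma$ can be extended to a test $X'$ for $\sigma'$. The manifold $X'$ is obtained from $X$ by blow-ups and by fiber sums along essential tori, all away from $\sigma$, and the embedding of $\sigma$ is unchanged. Each new summand is $p$-good for all but finitely many primes $p$, including every prime that is not bad.*

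*Proof.* A test is any manifold obtained by the following procedure, which follows the steps that build $\sigma$. We place the block of a free node in $V^{-1}$ and the block of a blocked node in $V^1$. We place the control block of a gate for the prime $q$ in $V^1$ if its distributor is satisfied, and in $V^q$ otherwise. With these choices, *at least one of the $r+1$ solid tori of every gate lies over a tied solid torus.*

We use the following remark twice. Blowing up a collar is the same as attaching a $(-1)$-framed 2-handle along a small unknot. If this unknot is the crossing circle of a positive crossing of a null-homologous knot, and has linking number zero with the knot, then the blown-up collar contains an annulus from the knot to the knot with that crossing changed. The annulus matches the null-homologous framings.

Start with the root block in $V^{-1}$. After one blow-up in an outer collar, the right-handed trefoil bounds a 0-framed disc outside the block. So we can embed a 2-handle there, and with it $\overline W$.

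Throughout the procedure we reserve the ties, and outer collars of the other solid tori $\tau_k$. Everything that has been used or reserved lies in a thickened 2-complex together with finitely many pieces that are each bounded by one 3-torus. The complement of this set is connected and contains the spare tori.

When a step requires a new block, we fiber sum with the appropriate $V^k$ along parallel copies of spare tori. The part of a distributor or gate that lies over the annuli is embedded in the reserved collars, which are the initial parts of the ties for the tied solid tori. The rest of it is a thickened arc, and we embed this along an arc in the connected complement. We reserve a little more room above it, so that every gate comes with an outer collar $A_{r+1}\times I_p\times[2,3]$.

It remains to embed the copy of $W$ on a gate. Choose one of its solid tori that lies over a tied one. By (P2) and the remark above, $4r$ blow-ups in the outer collar give an annulus from $\kappa$ to a copy of $J_0\#P$ in the chosen solid torus. Continue this annulus along the tie. The gate occupies its own subinterval $I$ of $\Theta_k$, so the annulus arrives at the boundary of $F\times[0,1]\times\overline I$. This is a neighborhood of a parallel copy of $F$ that no other gate uses.

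Fiber sum with $\Pi$ along this copy of $F$ and $F_\Pi$. Choose the gluing so that the arriving framed solid torus is identified with the neighborhood of the Legendrian curve used to define $\Pi$. The handle $h_\Pi$ now caps off the annulus. So $\kappa$ is the attaching circle of an embedded 0-framed 2-handle, and this handle contains $W$.

All the tori used are essential, by (B). The summands are $\Pi$ and $V^{\pm1}$, which are $p$-good for all $p$, and copies of $V^q$ with $q$ bad, which are $p$-good for $p\ne q$. This proves (3), and (1) follows from (A) and (B). Property (2) is clear from the procedure. ∎

We can now read off the trees from an embedding.

**Theorem 12.** *Let $f:R_{\mathcal S}\to R_{\mathcal T}$ be a smooth embedding, not assumed to preserve orientation. Then there are finite sets $B_x$ of nodes of $\mathcal T$, one for each node $x$ of $\mathcal S$, such that:*

1. *the set assigned to the root of $\mathcal S$ consists of the root of $\mathcal T$;*
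2. *if $x$ is a child of $w$, then every node in $B_x$ is a child of a node in $B_w$;*
3. *$\mathcal S(x)\subset\bigcup_{y\in B_x}\mathcal T(y)$ for every $x$.*

*Proof.* Suppose that $f$ reverses orientation. Since $R_{\mathcal S}$ contains $\operatorname{Tr}(J^*)$, some stage of $R_{\mathcal T}$ contains $\operatorname{Tr}(J)$. A test for that stage contradicts Lemma 3. So $f$ preserves orientation.

Let $Y_{(x)}\subset R_{\mathcal S}$ be the copy of $Y$ in the block of $x$. Suppose that a stage $\sigma$ of $R_{\mathcal T}$ contains the images under $f$ of the copies belonging to $x$ and to all its ancestors. For a test $X\supset\sigma$, let $X[x]$ be the result of twisting all these images by $1$. Let $X[x]^-$ be defined in the same way, except that $f(Y_{(x)})$ is twisted by $-1$. Put $n=|x|$.

*Claim.* Let $X$ be such a test for some colouring of $\mathcal T$.

(a) If no prime in $\mathcal Q_n$ is bad, then $sw(X[x]^-)=0$.

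(b) If $u\in\mathcal S(x)$ and no prime in $\mathcal P_{n,u}$ is bad, then $sw(X[x])=0$.

To prove (a), suppose that $sw(X[x]^-)\neq0$. Since $\mathcal Q_n$ is infinite, $X[x]^-$ is $p$-good for some $p\in\mathcal Q_n$. Consider the gate for $p$ on the edge distributor of $x$ in $R_{\mathcal S}$. Choose a compact set $K\subset R_{\mathcal S}$ that contains the copies of $Y$ belonging to $x$, to its ancestors and to the control block of this gate. Take $K$ so large that, after the twists of Lemma 9, it contains $\operatorname{Tr}(J)$. This trace misses the tori of the other ancestors of $x$, so it survives when those are twisted too.

Extend $X$ to a test $X'$ for a stage containing $\sigma\cup f(K)$. The operations that produce $X'$ take place away from $\sigma$, so they also produce $X'[x]^-$ from $X[x]^-$. Their tori are still essential, by (D). Since $p$ is not bad, (A) and (B) show that $X'[x]^-$ is $p$-good. By (D) it remains $p$-good after the image of the control block is twisted by $p$. But the manifold so obtained contains $\operatorname{Tr}(J)$ and an essential torus disjoint from it. This contradicts Lemma 3. The proof of (b) is the same, using the label distributor for $u$ at $x$.

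We now construct, by induction on the length of $x$, the set $B_x$, a colouring $C_x$ and a test $X_x$ for $C_x$. They will have the following properties, where $n=|x|$.

- The free nodes of length $n$ for $C_x$ are exactly those in $B_x$.
- Every descendant of a node in $B_x$ is free.
- $X_x[x]$ is defined, and $sw(X_x[x])\ne0$.

Let $w$ be the parent of $x$. Extend $X_w$ to a test $X$ for $C_w$ and for a stage $\sigma$ that also contains $f(Y_{(x)})$. Then $sw(X[w])\ne0$, by Lemma 11(3) together with (A) and (B), applied to a large prime. If $x$ is the root, we instead let $C_w$ be the colouring in which all nodes are free, take any test $X$ for a stage containing $f(Y_{(x)})$, and read $X[w]$ as $X$.

For $C_w$, every child of a free node of length $n-1$ is free. Hence all edge distributors for $\mathcal Q_n$ are satisfied. By part (a) of the claim, $sw(X[x]^-)=0$. The manifolds $X[x]^-$, $X[w]$ and $X[x]$ differ by twisting $f(Y_{(x)})$ by $-1$, $0$ and $1$. So (D) gives
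$$sw(X[x])=2\,sw(X[w])\neq0 .$$

Let $B_x$ be the finite set of nodes of length $n$ that occur in $\sigma$ and are free for $C_w$. It satisfies (1) and (2). Obtain $C_x$ from $C_w$ by blocking all other nodes of length $n$, together with their descendants. A stage contains the ancestors of each of its nodes, so $C_x$ and $C_w$ agree on $\sigma$. By Lemma 11(2), $X$ is also a test for $C_x$, and we put $X_x=X$.

Finally, let $u\in\mathcal S(x)$, and suppose that no node of $B_x$ has the label $u$. Then every label distributor for $\mathcal P_{n,u}$ in $R_{\mathcal T}$ lies on a node that is blocked for $C_x$, and so is satisfied. Part (b) of the claim gives $sw(X_x[x])=0$, a contradiction. This proves (3). ∎

*Proof of Theorem 1.* Consider labelled trees whose nodes are all finite sequences of natural numbers, and in which the labels at a node $s$ are binary strings of length $|s|$, coded as natural numbers. Such a tree is *normal* if $\mathcal T(s)\subset\mathcal T(s')$ whenever $s$ and $s'$ have the same length and $s\le s'$ in each coordinate. Write $\mathcal S\le_{\max}\mathcal T$ if there is a map $g$ on nodes, preserving length and extension, with $\mathcal S(s)\subset\mathcal T(g(s))$ for all $s$.

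Louveau and Rosendal [LR] proved that for every analytic quasi-order $\preceq$ there is a Borel map $z\mapsto\mathcal T_z$ into normal trees such that $z\preceq z'$ if and only if $\mathcal T_z\le_{\max}\mathcal T_{z'}$. So it is enough to show that, for normal trees, $\mathcal S\le_{\max}\mathcal T$ if and only if $R_{\mathcal S}$ embeds in $R_{\mathcal T}$.

Suppose that $g$ is given. By normality we may increase its coordinates, one level at a time, until it is injective. Lemma 8 then gives an embedding.

Conversely, an embedding gives sets $B_x$ as in Theorem 12. Let $g$ send the root to the root. If $x$ is a child of $w$, let $g(x)$ be $g(w)$ followed by the largest last coordinate of a node in $B_x$, or by $0$ if $B_x$ is empty. By induction, every $y\in B_x$ satisfies $y\le g(x)$ in each coordinate. By normality,
$$\mathcal S(x)\subset\bigcup_{y\in B_x}\mathcal T(y)\subset\mathcal T(g(x)).$$
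Thus $\mathcal S\le_{\max}\mathcal T$. ∎

*Proof of Theorem 2.* For a countable linear order $L$, let $\mathcal D(L)$ be the tree of finite sequences $(\ell_1,m_1),\dots,(\ell_j,m_j)$, where $\ell_1>\dots>\ell_j$ in $L$ and the $m_i$ are natural numbers. Code the pairs as natural numbers, and give every node the single label $0$. Let $L+1$ be $L$ with a new largest element. Put $R_L=R_{\mathcal D(L)}$ and $R'_L=R_{\mathcal D(L+1)}$.

Suppose that $L$ is not a well-order. Then $L$ and $L+1$ have the same maximal well-ordered initial segment $L_0$, and in each of them the rest is nonempty and has no least element. Say that a node has type $\ell$ if its last entry involves $\ell\in L_0$. All other nodes, including the root, have type $\infty$. In both trees, a node of type $\ell$ has infinitely many children of each type less than $\ell$, and no others. A node of type $\infty$ has infinitely many children of every type. So the trees are isomorphic, by a bijection built one level at a time. By Lemma 8, $R_L$ is diffeomorphic to $R'_L$.

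Suppose that $L$ is a well-order. Then both trees are well-founded, and the rank of the root of each is the corresponding order type. If $R'_L$ embedded in $R_L$, Theorem 12 would give finite sets $B_x$, all nonempty because every node has a label. By induction on the rank of $x$, property (2) gives
$$\operatorname{rank}x\le\max_{y\in B_x}\operatorname{rank}y .$$
At the root this says that the order type of $L+1$ is at most that of $L$, which is false. So the two manifolds are not diffeomorphic. The linear orders that are not well-orders form a complete analytic set [K], and the first assertion follows.

For the last assertion, let $(r_i)$ be a sequence of infinite binary strings. Take the tree whose root has children $(i,m)$, for $i,m\in\mathbb N$, and which has no other nodes. Label $(i,m)$ with the finite initial segments of $r_i$. Two sequences that enumerate the same set give isomorphic trees. Conversely, suppose that the manifold of $(r_i)$ embeds in that of $(r'_j)$. By Theorem 12, the initial segments of each $r_i$ occur among those of finitely many $r'_j$. One of these $r'_j$ shares infinitely many initial segments with $r_i$, and so equals it. Diffeomorphic manifolds therefore come from the same set. ∎

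**Remark.** The distinctions above cannot in general be seen on compact subsets. For $\omega\le\beta<\omega_1$, every compact subset of $R_{\mathcal D(\beta)}$ lies in the manifold of a finite subtree, and so embeds in $R_{\mathcal D(\omega)}$. These manifolds therefore all contain the same compact 4-manifolds. By Lemma 8 and the rank argument, they form a strictly increasing chain of length $\omega_1$ under embedding.

We have not shown that isomorphism of countable graphs reduces to diffeomorphism of exotic $\mathbb R^4$'s, so the exact Borel degree asked for in [BS] remains open. Also, although our blocks are ribbon $\mathbb R^4$'s, each $R_{\mathcal T}$ contains $\operatorname{Tr}(J^*)$ and so does not embed in the 4-sphere. We do not know whether Theorems 1 and 2 hold within the class of ribbon $\mathbb R^4$'s.
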